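# The Landau–Lifshitz–Gilbert equation with space-time white noise: well-posedness, spin-chain limit and the Néel–Brown law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the one-dimensional Landau–Lifshitz–Gilbert equation driven by space-time white noise. They are unique in law among energy solutions, for every initial law absolutely continuous with respect to the Gibbs measure. They are the fixed-temperature continuum limit of the stochastic Heisenberg chain. For these solutions we prove the Néel–Arrhenius law, find the sharp reversal rate of a short biaxial wire, and solve the optimal control problem with quadratic control cost. The key step is that weak and strong derivatives coincide for bounded functions on the path space of the sphere.

## 1. Introduction

Fix $I=[0,1]$, a damping constant $\alpha>0$, a temperature $\theta>0$, and an anisotropy $V\in C^\infty(\mathbb R^3)$ with $\min_{S^2}V=0$. For $m:I\to S^2$ put
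$$H(m)=\tfrac12\int_I|\partial_xm|^2+\mathcal V(m),\qquad \mathcal V(m)=\int_IV(m).$$
Let $G(y)h=y\times h-\alpha\,y\times(y\times h)$. Brown's model [8] of thermal fluctuations, applied to a wire, is
$$\partial_tm=G(m)\big(\partial_x^2m-V'(m)+u+\sigma\xi\big),\qquad \partial_xm|_{\partial I}=0,\qquad \sigma^2=\frac{2\alpha\theta}{1+\alpha^2}.\tag{1}$$
Here $u$ is a control and $\xi$ is $\mathbb R^3$-valued space-time white noise, as the fluctuation–dissipation relation requires. Solutions have Brownian regularity in $x$, so the nonlinearity has no classical meaning.

### 1.1 Previous results

The existing theory of (1) uses spatially regular noise; see [2, 3] for well-posedness and large deviations. Brzeźniak, Gokhale and Manna [1] construct optimal controls for one-dimensional noise, and express the hope that the white-noise equation can be solved. Brzeźniak, Gu and Li [4] prove an Arrhenius law for trace-class noise. They remove the regularisation only after the zero-temperature limit.

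More is known without the precession term $m\times\partial_x^2m$. Bruned, Gabriel, Hairer and Zambotti [5] construct local-in-time solutions by regularity structures. Röckner, Wu, Zhu and Zhu [6] construct a reversible process by Dirichlet forms. They leave the convergence of finite-dimensional approximations open and identify Markov uniqueness as the obstacle. The overdamped spin chain is known to converge to a deterministic equation when the temperature vanishes with the mesh [7].

Reversal rates were predicted by Brown [8] and Braun [9]. Rigorous Eyring–Kramers formulas exist for reversible gradient SPDEs [10–12] and for non-reversible finite-dimensional diffusions [13].

To my knowledge, none of the results below was known for (1).

### 1.2 Meaning of the equation

Let $E=C(I;S^2)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(I)$, and $\|\cdot\|_p$ for $L^p$ norms over a probability space. Let $\mu^0$ be the law on $E$ of the stationary Brownian motion with generator $\frac\theta2\Delta_{S^2}$. The Gibbs measure is
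$$\mu=Z^{-1}e^{-\mathcal V/\theta}\mu^0 .$$

Put $\ell_\varphi(m)=\langle m,\varphi\rangle$. Let $\mathcal C$ consist of the functions $F=f(\ell_{\varphi_1},\dots,\ell_{\varphi_k})$ with $f$ and $\varphi_i$ smooth, and set
$$\nabla F=\sum_i\partial_if\;m\times\varphi_i,\qquad \mathcal D(F)=\int\|\nabla F\|^2d\mu .$$
Thus $\langle\psi,\nabla F\rangle$ is the derivative of $F$ along the rotation $\dot m=\psi\times m$. Let $\mathbb H$ be the completion of $\mathcal C$ for the squared norm $\|F\|_2^2+\mathcal D(F)$. Section 2 shows that $\nabla$ is closable, so $\mathbb H\subset L^2(\mu)\subset\mathbb H^*$.

For $\psi\in H^1(I;\mathbb R^3)$ define, by stochastic integration in $x$,
$$\beta(\psi)=\int_I\psi'\cdot(m\times dm)+\langle\psi,m\times V'(m)\rangle\in L^2(\mu).$$
The Itô and Stratonovich integrals agree here. For smooth $m$ satisfying the boundary condition, the uncontrolled drift of (1), tested against $\varphi$, equals $-\beta(\varphi+\alpha\,m\times\varphi)$.

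Let $\Pi_n$ be the projection onto the orthonormal Neumann cosines $c_0,\dots,c_n$, and let $\kappa_n=\sum_{k\le n}c_k^2$. Set
$$B_n^\varphi=-\beta\big(\varphi+\alpha\,\Pi_nm\times\varphi\big)-2\alpha\theta\langle\kappa_nm,\varphi\rangle .$$
The finitely many random coefficients of $\Pi_nm$ are taken outside $\beta$ by linearity. The last term is the usual Stratonovich correction for the noise $\Pi_n\xi$.

Call a law $Q$ on $C([0,T];E)$ *tame* if there is $C$ such that, for all bounded Borel $F$ and $s\le t\le T$,
$$\mathbb E_Q|F(m_t)|\le C\|F\|_{L^1(\mu)},\qquad \mathbb E_Q\Big|\int_s^tF(m_r)dr\Big|^2\le C(t-s)\|F\|_{\mathbb H^*}^2 .\tag{2}$$

**Definition.** Let $W$ be a cylindrical Wiener process in $L^2(I;\mathbb R^3)$ on a filtered probability space. A continuous adapted $E$-valued process $(m_t)_{t\ge0}$ is an *energy solution* of (1) if:

1. its law on each $[0,T]$ is absolutely continuous with respect to some tame law;
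2. for all smooth $\varphi$ and all $t$, with the limit taken in probability,
$$\langle m_t-m_0,\varphi\rangle=\lim_n\int_0^tB_n^\varphi(m_s)ds+\int_0^t\big\langle G(m_s)^{\mathsf T}\varphi,\;u_sds+\sigma dW_s\big\rangle .$$

This adapts the notion developed for the Burgers equation in [15–17], from which we also take the resolvent approach to uniqueness.

### 1.3 Results

**Theorem 1 (well-posedness).** Let $u=0$ and $\nu\ll\mu$. There is a global energy solution with initial law $\nu$, and all such solutions have the same law $P_\nu$. The solution is Markov, with a semigroup $T_t$ that preserves $\mu$ and satisfies
$$\|T_t-\mu\|_{L^2(\mu)\to L^2(\mu)}\le e^{-ct}$$
for some $c>0$. It is locally Hölder continuous of every order below $1/4$ in $t$ and below $1/2$ in $x$.

The stochastic Heisenberg chain on $(S^2)^N$, driven by independent Brownian motions $w_i$ in $\mathbb R^3$, is
$$dm_i=G(m_i)\big(-N\partial_iH_N\,dt+\sigma\sqrt N\circ dw_i\big),\qquad H_N=\frac N2\sum_{i<N}|m_{i+1}-m_i|^2+\frac1N\sum_iV(m_i).$$
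Its Gibbs measure is $\mu_N\propto e^{-H_N/\theta}$. Place $m_i$ at $x_i=(i-\frac12)/N$, interpolate linearly, and extend as a constant near each endpoint. This identifies a configuration with an element of $\bar E=C(I;\{|y|\le1\})$.

**Theorem 2 (continuum limit).** Suppose the initial laws $\nu_N$ converge weakly to $\nu$ and the densities $d\nu_N/d\mu_N$ are uniformly integrable. Then the chain converges in law to $P_\nu$ in $C([0,\infty);\bar E)$.

Define the relaxation time by $t_{\rm rel}=\inf\{t:\|T_t-\mu\|_{L^2\to L^2}\le e^{-1}\}$. Fix a minimiser $o$ of $H$. Let $\hat H(m)$ be the infimum of the $h$ for which $m$ and $o$ lie in the same connected component of $\{H\le h\}\subset E$. The energy barrier is
$$H_*=\sup_{H(m)<\infty}\big(\hat H(m)-H(m)\big).$$
The deformation $m(s\,\cdot)$, $0\le s\le1$, shows that $H_*\le\max_{S^2} V$.

**Theorem 3 (Néel–Arrhenius law).** If $H_*>0$, then $\theta\log t_{\rm rel}\to H_*$ as $\theta\to0$. For
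$$V(y)=\tfrac12(ay_2^2+by_3^2),\qquad 0<a\le b,\tag{3}$$
the barrier is
$$H_*=\min_{\vartheta(0)=0}\int_0^{1/2}\big(\vartheta'^2+a\cos^2\vartheta\big)dx.\tag{4}$$
It equals $a/2$ for $a\le\pi^2$ and is strictly smaller for $a>\pi^2$.

Put $\Theta(k)=\prod_{n\ge1}(1+k/(\pi n)^2)=\sinh\sqrt k/\sqrt k$.

**Theorem 4 (sharp reversal rate).** Assume (3) with $a<b$ and $a<\pi^2$. Set
$$r_\theta=\frac{\lambda_+}{\pi}\sqrt{\frac{b\,\Theta(a)\Theta(b)}{(b-a)\,\Theta(-a)\Theta(b-a)}}\;e^{-a/(2\theta)},\qquad \lambda_+=\frac{\alpha(2a-b)+\sqrt{\alpha^2b^2+4a(b-a)}}2 .$$
As $\theta\to0$, the finite-dimensional distributions of $(m_{t/r_\theta})_{t\ge0}$ under $P_\mu$ converge to those of the stationary Markov chain that jumps at rate one between the constant configurations $e_1$ and $-e_1$.

This is Brown's single-domain rate, with a spin-wave correction given by the factors $\Theta$.

Call a progressively measurable control $u$, vanishing after time $T$, *admissible* if $\mathbb E\int_0^T\|u\|^2dt<\infty$ and the stochastic exponential of $-\sigma^{-1}\int\langle u,dW\rangle$ is a martingale.

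**Corollary 5 (optimal control).** Let $\nu\ll\mu$ and let $\Psi$ be a bounded Borel function on $C([0,T];E)$. Over energy solutions with initial law $\nu$ and admissible control,
$$\min\;\mathbb E\Big[\Psi(m)+\int_0^T\|u_t\|^2dt\Big]=-2\sigma^2\,\mathbb E_{P_\nu}\log\mathbb E_{P_\nu}\big[e^{-\Psi/(2\sigma^2)}\mid m_0\big].$$
The minimum is attained. Every optimal state process has law $D\,P_\nu$, where $D=e^{-\Psi/(2\sigma^2)}/\mathbb E_{P_\nu}[e^{-\Psi/(2\sigma^2)}\mid m_0]$.

**Scope.** We do not prove pathwise uniqueness, and we do not treat initial laws singular to $\mu$, such as a prescribed smooth datum. The sharp rate for $a\ge\pi^2$ is not addressed.

## 2. The chain and integration by parts

Write $\nabla_i=m_i\times\partial_i$ and $A(y)z=\alpha z+y\times z$. The generator of the chain is
$$L_NF=N\sum_i\big(\alpha\theta\Delta_iF-A(m_i)\nabla_iH_N\cdot\nabla_iF\big).$$
Hamiltonian vector fields on $S^2$ are divergence free, so
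$$-\int g\,L_NF\,d\mu_N=\theta N\sum_i\int\nabla_iF\cdot A(m_i)\nabla_ig\,d\mu_N=:\mathcal E_N(F,g).$$
The adjoint $L_N^*$ is obtained by transposing $A$. For $\psi_1,\dots,\psi_N\in\mathbb R^3$,
$$\theta\int\sum_i\psi_i\cdot\nabla_iF\,d\mu_N=\int F\beta_N(\psi)\,d\mu_N,\tag{5}$$
where
$$\beta_N(\psi)=\sum_i\psi_i\cdot\nabla_iH_N=N\sum_{i<N}(\psi_{i+1}-\psi_i)\cdot(m_i\times m_{i+1})+\frac1N\sum_i\psi_i\cdot(m_i\times V'(m_i)).$$

For $V=0$, $\mu_N$ is the law of a stationary isotropic random walk on $S^2$. The variable $1-m_i\cdot m_{i+1}$ is exponential of mean $\theta/N$, conditioned to be at most $2$. A general $V$ changes the density by a factor bounded above and below. The standard diffusion approximation gives $\mu_N\to\mu$ weakly on $\bar E$.

For $V=0$, the vectors $m_i\times m_{i+1}$ are martingale differences, and $m_{i+1}-m_i$ has conditional mean $O(1/N)$. Burkholder's inequality therefore gives, for every $V$ and uniformly in $N$,
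$$\|m(x)-m(y)\|_p\le C_p|x-y|^{1/2},\qquad \|\beta_N(\psi)\|_p^2\le C_p\Big(N\sum|\psi_{i+1}-\psi_i|^2+\frac1N\sum|\psi_i|^2\Big).\tag{6}$$

We use convergence in varying $L^2$ spaces, as in [18]. A bounded sequence $F_N\in L^2(\mu_N)$ converges *weakly* to $F\in L^2(\mu)$ if $\int F_Ng\,d\mu_N\to\int Fg\,d\mu$ for all $g\in C_b(\bar E)$. It converges *strongly* if for each $\varepsilon>0$ some $g\in C_b(\bar E)$ satisfies $\|F-g\|_2\le\varepsilon$ and $\limsup\|F_N-g\|_2\le\varepsilon$. The usual facts hold, also for Hilbert-valued functions:

- Bounded sequences have weakly convergent subsequences, and the norm is lower semicontinuous.
- Weak convergence with convergence of norms implies strong convergence.
- Inner products of a weakly and a strongly convergent sequence converge.

Let $\nabla^NF$ be the step function equal to $N\nabla_iF$ on $((i-1)/N,i/N]$. For $F\in\mathcal C$, it converges to $\nabla F$ boundedly and uniformly on compact subsets of $\bar E$, hence strongly.

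For smooth $\psi$ and $\psi_i=\psi(x_i)$, also $\beta_N(\psi)\to\beta(\psi)$ strongly. To see this, divide the chain into $k$ blocks. In a block $[p,q]$,
$$\sum_{p\le i<q}m_i\times m_{i+1}-m_p\times m_q=\sum_{p\le i<q}(m_i-m_p)\times(m_{i+1}-m_i).$$
Separate the martingale and drift parts on the right and use (6). This shows that $\beta_N(\psi)$ is within $Ck^{-1/2}+o(1)$ in $L^2(\mu_N)$ of
$$\sum_{0\le j<k}\psi'(\tfrac jk)\cdot\big(m(\tfrac jk)\times m(\tfrac{j+1}k)\big)+\langle\psi,m\times V'(m)\rangle .$$
This bounded continuous function tends to $\beta(\psi)$ in $L^2(\mu)$ as $k\to\infty$.

Passing to the limit in (5), applied to a product $Fg$, we find that $F\in\mathcal C$ and $Y=\nabla F$ satisfy
$$\theta\int\big(g\langle\psi,Y\rangle+F\langle\psi,\nabla g\rangle\big)d\mu=\int Fg\,\beta(\psi)\,d\mu\qquad(g\in\mathcal C,\ \psi\text{ smooth}).\tag{7}$$
This identity determines $Y$ from $F$. Hence $\nabla$ is closable, and (7) holds for all $F\in\mathbb H$.

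## 3. Weak derivatives are strong derivatives

Limits of lattice resolvents will only be known to satisfy (7). The next theorem shows that this is enough.

**Theorem 6.** If $F\in L^\infty(\mu)$ and $Y\in L^2(\mu;L^2(I;\mathbb R^3))$ satisfy (7), then $F\in\mathbb H$ and $\nabla F=Y$.

*Proof.* Assume $|F|\le1$. In this proof $\mathbb E$ refers to $\mu^0$, and constants may depend on $Y$, $V$ and $\theta$.

Approximate point evaluations by local averages and $\mathcal V$ by Riemann sums. Bounded convergence extends (7) to test functions $e^{\mathcal V/\theta}g(m(x_1),\dots,m(x_n))$ with $g$ smooth and $x_i\in I$ arbitrary. The potential terms cancel, leaving
$$\theta\,\mathbb E\Big[g\langle\psi,Y\rangle+F\sum_i\psi(x_i)\cdot\nabla_ig\Big]=\mathbb E\Big[Fg\int_I\psi'\cdot(m\times dm)\Big].\tag{8}$$
By density this holds for $\psi\in H^1$.

**Step 1: conditioning on a grid.** Let $h=2^{-k}$ with $k\ge1$, and let $\Lambda=(s+h\mathbb Z)\cap I=\{x_1<\dots<x_n\}$. Put $y_i=m(x_i)$ and $\mathcal G=\sigma(y_1,\dots,y_n)$. The law $\pi$ of $(y_i)$ has a smooth positive density. Set
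$$f_\Lambda(y)=\mathbb E[F\mid\mathcal G],\qquad v_\Lambda=\mathbb E\operatorname{Var}(F\mid\mathcal G).$$
Let $\chi_i$ be the hat functions of the grid, extended as constants near $\partial I$. They satisfy $\sum\chi_i=1$ and $\int\chi_i\le2h$. Put $J_i=\int_{x_i}^{x_{i+1}}m\times dm$, with $J_0=J_n=0$.

Use (8) with $\psi=\chi_ie_j$, once for $(F,Y)$ and once for $(1,0)$. The second identity computes $\nabla_i\log\pi$. Together they give, in the sense of distributions,
$$\nabla_if_\Lambda=\mathbb E\Big[\int\chi_iY\,dx\,\Big|\,\mathcal G\Big]-\frac1{\theta h}\operatorname{Cov}(F,J_{i-1}-J_i\mid\mathcal G).\tag{9}$$
In particular $f_\Lambda\in H^1(\pi)$.

The conditional fluctuation of $J_i$ is of order $h$, which is too large. However, $|\nabla_if_\Lambda|=|y_i\times\nabla_if_\Lambda|$, so only its tangential part matters. On $[x_i,x_{i+1}]$ let $r=1-y_i\cdot m=\frac12|m-y_i|^2$. Stratonovich calculus gives
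$$y_i\times(m\times\circ\,dm)=-m\circ dr-(1-r)\circ dm=-d(rm+m)+2r\circ dm .$$
Thus $y_i\times J_i$ is a $\mathcal G$-measurable vector plus
$$Z_i^+=2\int_{x_i}^{x_{i+1}}r\circ dm .$$
Since $\|r\|_p\le C_ph$ and $|d[r,m]|\le C|m-y_i|dx$, we have $\|Z_i^+\|_p\le C_ph^{3/2}$. By reversibility in $x$, the vector $y_i\times J_{i-1}$ has the same decomposition, with a remainder $Z_i^-$.

Given $\mathcal G$, the paths in different cells are independent. Bessel's inequality gives, for either sign,
$$\sum_i|\operatorname{Cov}(F,Z_i^\pm\mid\mathcal G)|^2\le h^3X\operatorname{Var}(F\mid\mathcal G),\qquad X=h^{-3}\max_{i,\pm}\mathbb E\big[|Z_i^\pm|^2\mid\mathcal G\big].$$
Bounding the fourth power of the maximum by a sum gives $\|X\|_2\le\|X\|_4\le Ch^{-1/4}$. Since $\operatorname{Var}(F\mid\mathcal G)\le1$, (9) yields
$$\mathcal D_\Lambda:=\frac1h\sum_i\mathbb E|\nabla_if_\Lambda|^2\le C+Ch^{-1/4}v_\Lambda^{1/2}.\tag{10}$$

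**Step 2: decay of $v_\Lambda$.** Let $k\ge2$ and $\Lambda'=(s+2h\mathbb Z)\cap I$. Given the values on $\Lambda'$, the values on $\Lambda\setminus\Lambda'$ are independent. A value $y$ with neighbours $y^-,y^+$ has density $\rho(y)\propto p_h(y^-,y)p_h(y,y^+)$, where $p_h$ is the transition density.

Suppose $d(y^-,y^+)\le\frac14$, and let $O$ be the geodesic ball of radius $\frac12$ about $y^-$. By the short-time heat kernel expansion, $\rho$ is comparable on $O$, uniformly in $h$, to a multiple of $e^{-U}$, where
$$U(y)=\frac{d(y^-,y)^2+d(y,y^+)^2}{2\theta h}.$$
The ball $O$ is convex and $\operatorname{Hess}U\ge c/h$ on it. The Bakry–Émery Poincaré inequality on $O$ therefore gives, for $|f|\le1$ and arbitrary $y^\pm$,
$$\operatorname{Var}_\rho f\le Ch\int|\nabla f|^2d\rho+4\rho(O^c)+\mathbf 1\{d(y^-,y^+)>\tfrac14\}.$$
The last two terms have expectation $O(h^3)$. A point with only one neighbour is treated in the same way. By the Efron–Stein inequality and (10),
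$$v_{\Lambda'}-v_\Lambda\le Ch^2(\mathcal D_\Lambda+1)\le Ch^{7/4}.$$
Under repeated refinement $v_\Lambda\to0$, by martingale convergence. Summing over the refinements gives $v_\Lambda\le Ch^{7/4}$. Inserting this in (10), we obtain
$$\sup_{s,h}\mathcal D_\Lambda<\infty.\tag{11}$$

**Step 3: averaging the grid.** The gradient of a function of point values is a sum of Dirac masses. We remove these by averaging over shifts. For $s\in(0,h)$, the grid $\Lambda_s=(s+h\mathbb Z)\cap I$ has $n=1/h$ points, and $\pi$ does not depend on $s$. For $f\in L^2((0,h);H^1(\pi))$ put
$$\mathcal Tf(m)=\frac1h\int_0^hf_s\big(m(s),m(s+h),\dots,m(s+1-h)\big)ds .$$

If $f$ is smooth, extend it smoothly to $\mathbb R^{3n}$ and replace $m$ by its cosine Fejér means. This gives elements of $\mathcal C$ that converge boundedly, together with their gradients. Hence $\mathcal Tf\in\mathbb H$, and its gradient at $s+(i-1)h$ is $h^{-1}\nabla_if_s$. Consequently
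$$\mathbb E\|\nabla\mathcal Tf\|^2=\frac1h\int_0^h\frac1h\sum_i\int|\nabla_if_s|^2d\pi\,ds .$$
By density, both conclusions hold for every $f$.

Take $f_s=f_{\Lambda_s}$. This family is weakly continuous in $L^2(\pi)$ and bounded in $H^1(\pi)$, so it is measurable in $H^1(\pi)$. By (11), $\mathcal Tf$ is bounded in $\mathbb H$ as $h\to0$. Also $\|\mathcal Tf-F\|_2^2\le Ch^{7/4}$. Weak compactness gives $F\in\mathbb H$, and (7) identifies its gradient. ∎

## 4. The limit of the chain

On $\mathbb H$ define
$$\mathcal E(F,g)=\theta\int\langle\nabla F,A(m)\nabla g\rangle\,d\mu .$$
The precession term is controlled by the damping term:
$$\mathcal E(F,F)=\alpha\theta\mathcal D(F),\qquad |\mathcal E(F,g)|^2\le\theta^2(1+\alpha^2)\mathcal D(F)\mathcal D(g).\tag{12}$$
So $LF=-\mathcal E(F,\cdot)$ defines a bounded operator $L:\mathbb H\to\mathbb H^*$. By the Lax–Milgram and Hille–Yosida theorems, its part in $L^2(\mu)$ generates a contraction semigroup $T_t$. We write $R_\lambda$ for the resolvent.

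**Lemma 7.** For $g\in C_b(\bar E)$ and $\lambda>0$, the functions $F_N=(\lambda-L_N)^{-1}g$ converge strongly to $R_\lambda g$.

*Proof.* We have $|F_N|\le\|g\|_\infty/\lambda$ and
$$\lambda\|F_N\|_2^2+\alpha\theta\int\|\nabla^NF_N\|^2d\mu_N=\int gF_N\,d\mu_N.\tag{13}$$
Take weak subsequential limits $F$ of $F_N$ and $Y$ of $\nabla^NF_N$. Apply (5) to $F_Nf$ with $f\in\mathcal C$. The limit is (7), so $F\in\mathbb H$ and $Y=\nabla F$ by Theorem 6.

Also $\mathcal E_N(F_N,f)\to\mathcal E(F,f)$. Thus $\lambda\int Ff\,d\mu+\mathcal E(F,f)=\int gf\,d\mu$ for all $f\in\mathcal C$, which means $F=R_\lambda g$. The right side of (13) now tends to $\lambda\|F\|_2^2+\alpha\theta\mathcal D(F)$. Both terms on the left are lower semicontinuous, so $\|F_N\|_2\to\|F\|_2$. ∎

In particular $\lambda R_\lambda$, and hence $T_t$, is Markovian.

Say that a continuous $E$-valued process solves **(MP)** if its one-time marginals are absolutely continuous with respect to $\mu$, and
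$$R_\lambda g(m_t)-\int_0^t(\lambda R_\lambda g-g)(m_s)ds$$
is a martingale for all $g\in C_b(\bar E)$ and $\lambda>0$. Integrating this identity gives
$$\mathbb E\Big[\int_0^\infty e^{-\lambda t}g(m_{s+t})dt\,\Big|\,\mathcal F_s\Big]=R_\lambda g(m_s).$$
By uniqueness of Laplace transforms, $\mathbb E[g(m_{s+t})\mid\mathcal F_s]=T_tg(m_s)$. So a solution of (MP) is Markov with semigroup $T_t$, and its initial law determines its law.

**Tightness.** First start the chain from $\mu_N$. Let $\chi_i$ be its interpolation hats and $\varphi_i=N\int\chi_i\varphi$. Then $\frac12(L_N-L_N^*)\ell_\varphi=-\beta_N((\varphi_i))$. Following Lyons and Zheng, subtract the Dynkin formulas for the chain and its time reversal on $[s,t]$. This gives
$$\langle m_t-m_s,\varphi\rangle=\tfrac12(M-M^*)-\int_s^t\beta_N((\varphi_i))(m_r)dr,$$
where $M,M^*$ are martingale increments with brackets at most $2\alpha\theta\|\varphi\|^2(t-s)$. By (6),
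$$\|\langle m_t-m_s,\varphi\rangle\|_p\le C_p\big((t-s)^{1/2}\|\varphi\|+(t-s)\|\varphi\|_{H^1}\big).$$
Take for $\varphi$ a bump of mass one and width $(t-s)^{1/2}\le1$, and use (6) again. We obtain
$$\|m_t(x)-m_s(y)\|_p\le C_p\big(|t-s|^{1/4}+|x-y|^{1/2}\big).$$
Kolmogorov's criterion gives tightness, and the Hölder regularity in Theorem 1 for any limit. Uniform integrability transfers tightness to the initial laws $\nu_N$.

**Identification.** By uniform integrability and stationarity of $\mu_N$, for each $\varepsilon>0$ there is $K$ such that
$$\mathbb E_{\nu_N}f(m_t)\le K\mu_N(f)+\varepsilon\qquad\text{for all }N,\ t\text{ and }0\le f\le1.$$
So every limit has marginals absolutely continuous with respect to $\mu$. By this bound and Lemma 7, we may replace $F_N$ in its Dynkin martingale by a fixed bounded continuous approximation of $R_\lambda g$, with arbitrarily small error in $L^1$. Hence every limit solves (MP).

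Let $P_\mu$ be the stationary limit. For $\nu\ll\mu$ set $P_\nu=\frac{d\nu}{d\mu}(m_0)P_\mu$. This is the unique solution of (MP) with initial law $\nu$. Theorem 2 follows once $P_\nu$ is identified with the energy solution.

## 5. Existence and uniqueness of energy solutions

**Lemma 8.** For smooth $\varphi$ and $n\ge1$,
$$\|B_n^\varphi-L\ell_\varphi\|_{\mathbb H^*}\le Cn^{-1/2},\qquad\|B_n^\varphi\|_2\le Cn^2 .$$

*Proof.* Write $\Pi_nm\times\varphi=\sum_{k\le n}\sum_{i\le3}\ell_{c_ke_i}\,c_ke_i\times\varphi$. Apply (7) to each term, with $F=\ell_{c_ke_i}$ and $\psi=c_ke_i\times\varphi$. Since $\sum_i(e_i\times\varphi)\cdot(m\times e_i)=-2\varphi\cdot m$, we get
$$\int gB_n^\varphi\,d\mu=-\theta\int\langle\varphi+\alpha\,\Pi_nm\times\varphi,\nabla g\rangle\,d\mu .$$
Since $\nabla g\perp m$,
$$(L\ell_\varphi)(g)=-\theta\int\langle\varphi+\alpha\,m\times\varphi,\nabla g\rangle\,d\mu .$$
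Integration by parts in $x$ gives $\|\ell_{c_ke_i}\|_2\le C/k$ for $k\ge1$. Hence $\int\|m-\Pi_nm\|^2d\mu\le C/n$, which proves the first bound. The second follows from $\|\beta(\psi)\|_2\le C\|\psi\|_{H^1}$. ∎

Under a tame law $Q$, the map $F\mapsto\int_0^tF(m_s)ds$ extends continuously to $\mathcal A_t:\mathbb H^*\to L^2(Q)$. By Lemma 8, the limit in the definition of an energy solution is $\mathcal A_t(L\ell_\varphi)$. We will use repeatedly that convergence in $Q$-probability implies convergence in $P$-probability when $P\ll Q$.

**Lemma 9 (chain rule).** Let the law of $m$ be absolutely continuous with respect to a tame law $Q$. Then $\mathcal A_t(L\ell_\varphi)$ has a continuous version. Write $\ell_i=\ell_{\varphi_i}$, and suppose each
$$M^i_t=\ell_i(m_t)-\ell_i(m_0)-\mathcal A_t(L\ell_i)$$
is a local martingale. Then for $F=f(\ell_1,\dots,\ell_k)\in\mathcal C$,
$$F(m_t)-F(m_0)=\sum_i\mathcal A_t(\partial_if\,L\ell_i)+\sum_i\int_0^t\partial_if\,dM^i+\frac12\sum_{i,j}\int_0^t\partial_{ij}f\,d[M^i,M^j].$$

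*Proof.* Let $a^n_t=(\int_0^tB_n^{\varphi_i}(m_r)dr)_i$ and $a^n_{s,t}=a^n_t-a^n_s$. For $n'\ge n$, Lemma 8 and (2) give
$$\mathbb E_Q|a^n_{s,t}|^2\le Cn^4(t-s)^2,\qquad\mathbb E_Q|a^{n'}_{s,t}-a^n_{s,t}|^2\le C(t-s)/n .$$
Splitting at $n\approx(t-s)^{-1/5}$ gives $\sup_n\mathbb E_Q|a^n_{s,t}|^2\le C(t-s)^{6/5}$. By dominated convergence, $(a^n)$ is Cauchy in $L^2(Q;H^\gamma(0,T))$ for $\frac12<\gamma<\frac35$. The space $H^\gamma$ embeds continuously in the continuous paths of finite $1/\gamma$-variation [20]. So $a^n$ converges in probability in $q$-variation, where $q=1/\gamma<2$.

Let $X=(\ell_i(m))_i$ and $X^n=X_0+a^n+M$. Apply Itô's formula to $f(X^n)$. The stochastic integral and bracket terms converge to those in the statement.

Choose $p>2$ with $1/p+1/q>1$. The continuous local martingale $M$ has finite $p$-variation, so $f'(X^n)-f'(X)\to0$ in $p$-variation, in probability. Young's estimate gives $\int_0^t(f'(X^n)-f'(X))\,da^n\to0$. Finally,
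$$\int_0^tf'(X)\,da^n=\sum_i\mathcal A_t(\partial_if\,B_n^{\varphi_i})\longrightarrow\sum_i\mathcal A_t(\partial_if\,L\ell_i),$$
because multiplication by an element of $\mathcal C$ is bounded on $\mathbb H^*$. ∎

The product rule in $\mathcal E$ gives the matching identity in $\mathbb H^*$:
$$LF=\sum_i\partial_if\,L\ell_i+\alpha\theta\sum_{i,j}\partial_{ij}f\,\langle m\times\varphi_i,m\times\varphi_j\rangle.\tag{14}$$

**Existence.** Work under $P_\mu$. For $F$ in the $L^2$-domain of $L$, the Dynkin martingale $M^F$ satisfies $\mathbb E(M^F_t)^2=2t\,\mathcal E(F,F)$.

Given bounded $g$ and $t\le T$, take $F=R_{1/t}g$. Testing the resolvent equation with $F$ gives
$$t^{-1}\|F\|_2^2+\mathcal E(F,F)\le C_T\|g\|_{\mathbb H^*}^2 .$$
Together with stationarity and the identity
$$\int_0^tg(m_s)ds=\frac1t\int_0^tF(m_s)ds-F(m_t)+F(m_0)+M^F_t,$$
this proves that $P_\mu$ is tame.

The domain of $L$ is dense in $\mathbb H$. So $M^F_t=F(m_t)-F(m_0)-\mathcal A_t(LF)$ is a square-integrable martingale for every $F\in\mathbb H$. Apply Lemma 9 and (14) to $\ell_\varphi^2$. They show that
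$$[M^{\ell_\varphi}]_t-2\alpha\theta\int_0^t\|m_s\times\varphi\|^2ds$$
is a continuous martingale of finite variation, hence zero.

Now $2\alpha\theta\|m\times\varphi\|^2=\sigma^2\|G(m)^{\mathsf T}\varphi\|^2$. The martingale representation theorem [21, Theorem 8.2], applied in the dual of $H^1(I;\mathbb R^3)$, gives a cylindrical Wiener process $W$ on an extension with
$$M^{\ell_\varphi}=\sigma\int\langle G(m)^{\mathsf T}\varphi,dW\rangle .$$
Thus $P_\mu$ is the law of an energy solution. Weighting by $\frac{d\nu}{d\mu}(m_0)$ gives one with law $P_\nu$.

**Uniqueness.** Let $m$ be any energy solution with $u=0$. By Lemma 9 and (14), for $F\in\mathcal C$ the process $M^F_t=F(m_t)-F(m_0)-\mathcal A_t(LF)$ is a continuous local martingale with bracket $2\alpha\theta\int_0^t\|\nabla F(m_s)\|^2ds$.

Let $F=R_\lambda g$ with $g$ bounded, and choose $F_k\in\mathcal C$ converging to $F$ in $\mathbb H$. By (2), the brackets of $M^{F_k}-M^{F_l}$ tend to zero in probability. So $M^{F_k}$ converges to a continuous local martingale. Again by (2), its value at each $t$ is almost surely
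$$F(m_t)-F(m_0)-\int_0^t(\lambda F-g)(m_s)ds .$$
It is bounded on bounded time intervals, hence a martingale. Thus $m$ solves (MP) and has law $P_\nu$.

This proves Theorems 1 and 2, apart from the exponential decay, which is proved in §7.1.

## 6. Proof of Corollary 5

Put $\gamma=2\sigma^2$. Given an admissible control, let $\zeta$ be its stochastic exponential. Under the equivalent measure $\zeta_T\mathbb P$, Girsanov's theorem makes $m$ an uncontrolled energy solution with initial law $\nu$. By Theorem 1 its law is $P_\nu$. Jensen's inequality gives
$$\mathbb E_{P_\nu}[e^{-\Psi/\gamma}\mid m_0]=\mathbb E[\zeta_Te^{-\Psi/\gamma}\mid m_0]\ge\exp\Big(-\frac1\gamma\,\mathbb E\Big[\Psi+\int_0^T\|u\|^2dt\,\Big|\,m_0\Big]\Big).$$
This is the lower bound. Equality forces $\zeta_T=1/D$, so that $m$ has law $D\,P_\nu$.

For attainment, start from an uncontrolled solution and put $D_t=\mathbb E[D\mid\mathcal F_t]$. This martingale is bounded above and away from zero, and $D_0=1$. Write its covariation with $W$ as $\int z_tdt$, and set $u=\sigma z/D$. Under $\mathbb Q=D\,\mathbb P$, the process $W-\sigma^{-1}\int u\,dt$ is Wiener, and $m$ is an energy solution with control $u$.

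The conditional expectations $\mathbb E_{\mathbb Q}[\int_\tau^T\|u\|^2dt\mid\mathcal F_\tau]$ are bounded uniformly over stopping times $\tau$. So $u$ is admissible, by the BMO criterion for exponential martingales [22]. In Itô's formula for $D_t\log D_t$, any jump terms are nonnegative by convexity. Hence
$$\mathbb E_{\mathbb Q}\log D\ge\frac12\,\mathbb E\int_0^T\frac{\|z_t\|^2}{D_t}dt=\frac1\gamma\,\mathbb E_{\mathbb Q}\int_0^T\|u\|^2dt .$$
The cost is therefore at most $\mathbb E_{\mathbb Q}[\Psi+\gamma\log D]$, which is the lower bound. ∎

## 7. The Arrhenius law

### 7.1 Functional inequalities

Let $B$ be a Brownian motion in $\mathbb R^3$. Let $\varrho$ be the law on $E$ of the solution of
$$dm=\sqrt\theta\,m\times\circ\,dB+b(x,m)dx,$$
where the smooth tangent fields $b(x,\cdot)$ have covariant derivative bounded by $K_0$. The noise acts by rotations, so the derivative flow has norm at most $e^{K_0}$. For $F\in\mathcal C$, the gradient of $F(m)$ in $m(0)$ is thus bounded by $e^{K_0}\|\nabla F\|$, and its Malliavin derivative by $\sqrt\theta e^{K_0}\|\nabla F\|$. If the law of $m(0)$ has Poincaré constant $C_0$, the Gaussian Poincaré inequality gives
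$$\operatorname{Var}_\varrho F\le e^{2K_0}(C_0+\theta)\int\|\nabla F\|^2d\varrho.\tag{15}$$

Let $C_P$ be the best constant in $\operatorname{Var}_\mu F\le C_P\mathcal D(F)$. It is finite, by (15) with $b=0$ and the boundedness of $\mathcal V$. By (12), $\|T_t-\mu\|\le e^{-\alpha\theta t/C_P}$. This completes Theorem 1.

Conversely, let $F\in\mathbb H$ have mean zero and put $g=\int_0^\infty T_tF\,dt$. Then $\|g\|_2\le2t_{\rm rel}\|F\|_2$, so $\alpha\theta\mathcal D(g)\le2t_{\rm rel}\|F\|_2^2$. Applying (12) to $\|F\|_2^2=\mathcal E(g,F)$ gives the first of the inequalities
$$\frac{\alpha\,C_P}{2\theta(1+\alpha^2)}\le t_{\rm rel}\le\frac{C_P}{\alpha\theta}.\tag{16}$$

From now on $\theta\le1$, and constants do not depend on $\theta$. On $S^2$, for $\|f\|_2=1$, Jensen's and Sobolev's inequalities give
$$\operatorname{Ent}f^2\le\log\int f^4\le\theta\|\nabla f\|_2^2+C/\theta .$$
Combine this with the Gaussian logarithmic Sobolev inequality and the derivative bounds above. This proves, first with $\mu^0$ in place of $\mu$,
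$$\operatorname{Ent}_\mu F^2\le C\theta\,\mathcal D(F)+C\theta^{-1}\|F\|_2^2.\tag{17}$$
To pass to $\mu$, apply the $\mu^0$ version to $F\sqrt{d\mu/d\mu^0}$, and use $|\log d\mu/d\mu^0|\le C/\theta$ and $\|\nabla\mathcal V\|\le C$.

The next lemma gives a local Poincaré inequality near every path of finite energy, whether or not $H$ is convex there.

**Lemma 10.** Let $H(\gamma)<\infty$ and $\delta>0$. There is an open neighbourhood $O$ of $\gamma$ in $E$ such that, for small $\theta$ and all $F\in\mathbb H$,
$$\inf_{c\in\mathbb R}\int_O(F-c)^2d\mu\le e^{\delta/\theta}\mathcal D(F).$$

*Proof.* We compare $\mu$ with a diffusion that tracks $\gamma$. For large $K$ put $k(x)=K(2-x)$. Let $P_z$ denote projection onto $z^\perp$, and solve
$$z'=-kP_z\gamma,\qquad z(1)=\gamma(1).$$
As $x$ decreases, $z$ moves towards $\gamma$ with speed $k\sin d(z,\gamma)$. So, as long as $d(z,\gamma)\le\pi/2$,
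$$d(z(x),\gamma(x))\le\int_x^1e^{-2K(y-x)/\pi}|\gamma'(y)|\,dy\le CK^{-1/2}.$$
For large $K$ this therefore holds on all of $I$. Young's convolution inequality then gives $\|z-\gamma\|\le C/K$.

Let $S(x,y)=-k(x)(1-y\cdot z(x))$. Take the diffusion $\varrho$ whose drift is the spherical gradient of $S(x,\cdot)$ and whose initial density is proportional to $e^{S(0,\cdot)/\theta}$. We have
$$\partial_xS+\tfrac12|\nabla_{S^2}S|^2=K(1-y\cdot z)+\tfrac12k^2|P_z(y-\gamma)|^2-\tfrac12k^2|P_z\gamma|^2 .$$
By Girsanov's theorem and Itô's formula, $d\varrho/d\mu$ is proportional to $\exp((\mathcal V-U)/\theta+O_K(1))$, where
$$U(m)=K\big(1-m(1)\cdot z(1)\big)+\tfrac K2\|m-z\|^2+\tfrac12\|kP_z(m-\gamma)\|^2 .$$

The functional $\mathcal V$ is Lipschitz in $L^2(I)$, and $U(\gamma)\le C/K$. Hence for every $m\in E$,
$$(\mathcal V-U)(m)\le\mathcal V(z)+C\|m-z\|-\tfrac K2\|m-z\|^2\le(\mathcal V-U)(\gamma)+C/K .$$
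Fix $K$ large. By continuity of $\mathcal V-U$, there is a neighbourhood $O$ of $\gamma$ with
$$\sup_E\frac{d\varrho}{d\mu}\le Ce^{\delta/(2\theta)}\inf_O\frac{d\varrho}{d\mu}.$$
The lemma now follows from (15), provided $C_0\le C/\theta$.

To check this, note that the initial law has uniform azimuth and an independent height $t\in[-1,1]$ with density $\rho(t)\propto e^{\kappa t}$, where $\kappa=2K/\theta$. This density is increasing and $\rho(1)\le\kappa+\frac12$. So
$$\operatorname{Var}_\rho f\le2\int f'(t)^2\rho([-1,t])\,\rho([t,1])\,dt\le(2\kappa+1)\int(1-t^2)f'(t)^2\rho(t)\,dt .$$
Tensorising with the azimuth gives $C_0\le2\kappa+1$. ∎

### 7.2 Proof of Theorem 3

By (16), it suffices to show $\theta\log C_P\to H_*$. This is an infinite-dimensional form of the theorem of Holley, Kusuoka and Stroock [19]. By the Freidlin–Wentzell theorem and Varadhan's lemma, $\mu$ satisfies a large deviation principle on $E$ with speed $1/\theta$ and good rate function $H$.

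**Lower bound.** Suppose $H(m)<h<\hat H(m)$. The compact set $\{H\le h\}$ splits into two disjoint compact sets, one containing $m$ and the other $o$. By the Stone–Weierstrass theorem and composition with a smooth step function, some $F\in\mathcal C$ equals $1$ near the first and $0$ near the second. The large deviation bounds give
$$\limsup\theta\log\mathcal D(F)\le-h,\qquad\liminf\theta\log\operatorname{Var}_\mu F\ge-H(m).$$
Hence $\liminf\theta\log C_P\ge H_*$.

**Upper bound.** Fix $\delta>0$. For each $\gamma$ of finite energy choose $O_\gamma$ as in Lemma 10. Shrink it so that $\mu(O_\gamma)\le e^{-(H(\gamma)-\delta)/\theta}$ for small $\theta$. Given $F\in\mathbb H$, let $c_\gamma$ be its mean on $O_\gamma$.

Fix $m$ of finite energy. One component of $\{H\le\hat H(m)+\delta\}$ contains both $m$ and $o$. So there is a finite chain of sets $O_\gamma$ from $O_m$ to $O_o$ whose consecutive intersections meet this component. Each such intersection has measure at least $e^{-(\hat H(m)+2\delta)/\theta}$ for small $\theta$. Lemma 10 gives
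$$|c_m-c_o|^2\le Ce^{(\hat H(m)+3\delta)/\theta}\mathcal D(F),$$
and therefore
$$\int_{O_m}(F-c_o)^2d\mu\le Ce^{(H_*+4\delta)/\theta}\mathcal D(F).\tag{18}$$

Cover $\{H\le h+1\}$ by finitely many sets $O_m$. The complement $E_0$ of their union has $\mu(E_0)\le e^{-h/\theta}$ for small $\theta$. For $g=F-c_o$, the entropy inequality gives
$$\frac h\theta\int_{E_0}g^2d\mu\le\operatorname{Ent}_\mu g^2+\|g\|_2^2\log2 .$$
For $h$ large, independently of $\theta$, (17) then gives $\int_{E_0}g^2d\mu\le\mathcal D(F)+\frac12\|g\|_2^2$. Adding the estimates (18), we conclude that $C_P\le Ce^{(H_*+4\delta)/\theta}$.

**The barrier for (3).** Any $m$ can be deformed to a constant without raising $H$ above $H(m)$. Choose $x_0$ minimising $V(m(x))$. Insert a growing constant piece at $x_0$, pushing the rest of the path out through the ends of $I$. Neither term of $H$ increases, and the deformation ends at the constant $m(x_0)$. A constant can then be moved along a meridian to the nearer of $\pm e_1$ while $V$ decreases. Taking $o=e_1$, we get $H_*=\hat H(-e_1)$.

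A connected set containing $\pm e_1$ contains some $m$ with $m_1(\frac12)=0$. For $\vartheta=\arcsin m_1$ we have $|\vartheta'|\le|\partial_xm|$ and $V(m)\ge\frac a2\cos^2\vartheta$. So $H_*$ is at least the minimum in (4).

Conversely, take a minimiser of (4) with values in $[0,\pi/2]$; such a minimiser is obtained by folding. Translate it to start at $x=\frac12$ and extend it oddly. The energy of $m=(\sin\vartheta,\cos\vartheta,0)$ equals the minimum in (4). The function $V(m(x))$ attains its minimum at a symmetric pair of points. The two corresponding deformations join $m$ to $e_1$ and to $-e_1$. This proves (4).

Finally, $\int_0^{1/2}\vartheta'^2\ge\pi^2\int_0^{1/2}\vartheta^2$ gives $H_*=a/2$ for $a\le\pi^2$. Testing with $\varepsilon\sin\pi x$ gives $H_*<a/2$ for $a>\pi^2$. ∎

## 8. The sharp reversal rate

We prove Theorem 4 using a resolvent, as in [14], and an error-function test profile, as in [13]. The flux through the saddles $\pm e_2$ is computed with rigid rotations, which preserve $\mu^0$. A bar denotes the average over $I$, and $c$ denotes small positive constants.

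### 8.1 The saddle

Put $d=b-a$, $\Sigma=\operatorname{diag}(-a,d)$ and $\eta=\theta^{-1/2}(m_1,m_3)$. Then, exactly,
$$\mathcal V(m)=\tfrac a2+\theta q,\qquad q=q(\eta)=\tfrac12\int_I\eta\cdot\Sigma\eta .$$
Let $A_0=\begin{pmatrix}\alpha&1\\-1&\alpha\end{pmatrix}$. The negative eigenvalue of $\Sigma A_0$ is $-\lambda_+$. Choose an eigenvector $p$ with $\alpha|p|^2=\lambda_+$, and put $v=A_0p$. Then
$$\Sigma v=-\lambda_+p,\qquad p\cdot v=\lambda_+,\qquad(\Sigma+pp^{\mathsf T})v=0,\qquad\frac{p_1^2}a-\frac{p_2^2}d=1.\tag{19}$$
Choose the sign so that $p_1>0$. Then $v_1>0$ and $v\cdot\Sigma v<0$. Define
$$w=p_1\bar m_1+p_2\bar m_2\bar m_3,\qquad f=\sqrt{2/\pi}\int_0^{w/\sqrt\theta}e^{-s^2/2}ds\in\mathcal C .$$
The rotation by $\pi$ about $e_3$ preserves $\mu$ and $\mathcal E$. It exchanges the two wells and the two saddles, and sends $f$ to $-f$.

Let $\psi\in\mathbb R^3$ be the value of $A(m)\nabla w$ at $m\equiv e_2$. Direct calculation gives $\psi\times e_2=v_1e_1+v_2e_3$.

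### 8.2 Laplace estimates

Let $\omega$ be the law of planar Brownian motion on $I$ with Lebesgue initial measure, and let $E^+=\{m_2(0)>0\}$. If $g$ is bounded and continuous with bounded support in $C(I;\mathbb R^2)$, Brownian scaling gives
$$\frac{4\pi}\theta\int_{E^+}g(\eta)\,d\mu^0\longrightarrow\int g\,d\omega.\tag{20}$$
Under $\omega$, the mean $\bar\eta$ has Lebesgue measure. The other cosine coefficients are independent Gaussians of variance $(\pi n)^{-2}$.

We also need the following tail bound: for some $\varepsilon>0$,
$$\int\exp\big(-q-w^2/\theta+\varepsilon\sup|\eta|^2\big)\,d\mu^0\le C\theta.\tag{21}$$
To prove it, let $p^r=(p_1,rp_2)$ with $|r|\le1$. By (19), $\det(\Sigma+2p^r(p^r)^{\mathsf T})\ge ad$, with equality at $r=1$. These matrices have positive second diagonal entry, so they are uniformly positive definite. Taking $r=\bar m_2$ gives
$$q+w^2/\theta\ge c|\bar\eta|^2-\tfrac a2\|\eta_1-\bar\eta_1\|^2 .$$
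For $6\varepsilon\le c$, the exponent in (21) is therefore at most
$$-\varepsilon|\eta(0)|^2+8\varepsilon\sup|\eta-\eta(0)|^2+\tfrac a2\|\eta_1-\bar\eta_1\|^2 .$$

Given $m(0)$, each $\eta_i-\eta_i(0)$ is a martingale $M$ with $d[M]\le dx$, plus a drift bounded by $\sqrt\theta$. Such an $M$ is the average of the two Brownian motions $M\pm\int\sqrt{1-[M]'}\,dB$, where $B$ is independent. By Jensen's inequality, convex functionals of $M$ have expectation at most their Brownian value.

For Brownian motion, $\mathbb E\exp(\frac{a'}2\|B-\bar B\|^2)<\infty$ when $a'<\pi^2$. Since $a<\pi^2$, Hölder's inequality bounds the conditional expectation of the integrand in (21) by $Ce^{-\varepsilon|\eta(0)|^2}$, for small $\varepsilon$. Integrating over $m(0)$ proves (21).

The same argument applies at the wells, with coordinates $\theta^{-1/2}(m_2,m_3)$ and no negative term. With the analogue of (20) at $\pm e_1$, it gives
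$$Z\sim\theta\,\big(ab\,\Theta(a)\Theta(b)\big)^{-1/2}.\tag{22}$$

### 8.3 Reduction to a flux identity

Put $\lambda=2r_\theta$ and $F=\lambda R_\lambda f$. Then $|F|\le1$, $F$ is odd under the symmetry above, and $\alpha\theta\mathcal D(F)\le\lambda$. The measure $\mu$ concentrates at $\pm e_1$, where $f\to\pm1$. By Lemma 10 at $\gamma=e_1$, with $\delta<a/2$, there are constants $c_\theta\in[-1,1]$ such that
$$\|F-c_\theta f\|_{L^2(\mu)}\to0.\tag{23}$$
In §8.4 we prove
$$\mathcal E(F,f)=\lambda\,(c_\theta+o(1)).\tag{24}$$

Assume this for the moment. The resolvent equation tested against $f$ reads $\lambda\int Ff\,d\mu+\mathcal E(F,f)=\lambda\|f\|_2^2$, so $c_\theta\to\frac12$. Hence
$$\lambda^{-1}LF=F-f=-F+o(1)\quad\text{in }L^2(\mu).$$
Duhamel's formula now gives $T_{t/r_\theta}f=e^{-2t}f+o(1)$ in $L^2(\mu)$.

Every $g\in C_b(E)$ equals $g(e_1)\frac{1+f}2+g(-e_1)\frac{1-f}2+o(1)$ in $L^2(\mu)$, and $f^2=1+o(1)$. Iterating the Markov property proves Theorem 4.

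### 8.4 Proof of (24)

Let $Y=\mathbf 1_{E^+}e^{-q-w^2/(2\theta)}A(m)\nabla w$. By symmetry,
$$\mathcal E(F,f)=2\sqrt{2/\pi}\;\frac\theta Z\,e^{-a/(2\theta)}\,\mathcal J(Y),\qquad\mathcal J(Y):=\theta^{-1/2}\int\langle\nabla F,Y\rangle\,d\mu^0.\tag{25}$$
By (22), $\int\|\nabla F\|^2e^{-q}d\mu^0=Ze^{a/(2\theta)}\mathcal D(F)\le C$. So every field $X$ satisfies
$$|\mathcal J(X)|\le C\,\mathcal N(X),\qquad\mathcal N(X)^2:=\theta^{-1}\int\|X\|^2e^q\,d\mu^0.\tag{26}$$
We approximate $Y$ in the norm $\mathcal N$ by a field whose flux can be computed.

On subsets of $E^+$ where $\eta$ is bounded, $Y=\psi k(\eta)+o(1)$ uniformly, with
$$k(\eta)=\exp\big(-q(\eta)-\tfrac12(p\cdot\bar\eta)^2\big).$$
By (19), $k$ is invariant under $\eta\mapsto\eta+sv$.

Choose $0\le\zeta\in C_c^\infty(\mathbb R)$ with $\int\zeta=\lambda_+$. Let $\tau_R$ be a Lipschitz cutoff with values in $[0,1]$, equal to $1$ on the uniform ball of radius $R$ and to $0$ outside radius $R+1$. Put
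$$k_R(\eta)=k(\eta)\,\tau_R\big(\eta-\lambda_+^{-1}(p\cdot\bar\eta)v\big),\qquad g(\eta)=k_R(\eta)\,\zeta(p\cdot\bar\eta).$$
Then $g$ is bounded and Lipschitz, with bounded support, and $\int_{\mathbb R}g(\eta-sv)\,ds=k_R(\eta)$. Moreover,
$$\lim_{R\to\infty}\int g\,d\omega=\int k(\eta)\zeta(p\cdot\bar\eta)\,d\omega=\lambda_+\sqrt{\frac{2\pi}{ad\,\Theta(-a)\Theta(d)}}.\tag{27}$$
For the last equality, invariance along $v$ shows that the integral depends only on $\int\zeta$. We may therefore compute it with $\zeta(s)=\lambda_+(2\pi)^{-1/2}e^{-s^2/2}$, using $\det(\Sigma+2pp^{\mathsf T})=ad$.

The set $\{V<a/2\}\subset S^2$ has two components, distinguished by the sign of $y_1$. Since $v_1>0$ and $v\cdot\Sigma v<0$, there is a smooth path $(Q_t)_{|t|\le1}$ in $SO(3)$ with
$$Q_t=\exp(t\,\psi\times)\text{ near }t=0,\qquad Q_{\pm1}e_2=\pm e_1,\qquad V(Q_te_2)\le\tfrac a2-ct^2 .$$
Let $\psi_t$ be its angular velocity. Set
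$$g_\theta=\mathbf 1_{E^+}g(\eta),\qquad Y_R=\theta^{-1/2}\int_{-1}^1\psi_t\;g_\theta\circ Q_t^{-1}\,dt .$$
Rotation invariance of $\mu^0$ gives the exact identity
$$\mathcal J(Y_R)=\theta^{-1}\int(F\circ Q_1-F\circ Q_{-1})\,g_\theta\,d\mu^0 .$$
It holds for cylinder functions by the fundamental theorem of calculus, and for $F\in\mathbb H$ by density.

The functions $g_\theta\circ Q_{\pm1}^{-1}$ are supported within $C_R\sqrt\theta$ of $\pm e_1$. There $\theta^{-1}\mu^0\le C_R\,\mu$, by (22). So (20) and (23) give
$$\mathcal J(Y_R)=\frac{c_\theta}{2\pi}\int g\,d\omega+o(1).\tag{28}$$

It remains to compare $Y_R$ with $Y$. Split the integral defining $Y_R$ at $|t|=s_0\sqrt\theta$. On the support of $g_\theta$ we have $m=e_2+O_R(\sqrt\theta)$, and the spherical gradient of $V$ at $Q_te_2$ is $O(|t|)$. Hence on that support
$$q\circ Q_t\le C_R-\frac{ct^2}{2\theta}.$$
By Minkowski's inequality and rotation invariance, the part with $|t|>s_0\sqrt\theta$ has $\mathcal N$-norm at most $C_R\int_{|s|>s_0}e^{-cs^2/4}ds$.

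The remaining part is supported in a subset of $E^+$ where $\eta$ is bounded. It equals $\psi\int_{-s_0}^{s_0}g(\eta-sv)\,ds+o(1)$ uniformly. By (21), the part of $Y$ where $\sup|\eta|$ is large has uniformly small $\mathcal N$-norm. Apply (20) and then let $s_0\to\infty$. This yields
$$\limsup_{\theta\to0}\mathcal N(Y-Y_R)^2\le C\int(k-k_R)^2e^q\,d\omega .$$
The right side tends to zero as $R\to\infty$, because $\int k^2e^q\,d\omega<\infty$.

By (26), (27) and (28),
$$\mathcal J(Y)=\frac{c_\theta\lambda_+}{\sqrt{2\pi\,ad\,\Theta(-a)\Theta(d)}}+o(1).$$
Substituting this and (22) in (25) gives $\mathcal E(F,f)=2r_\theta(c_\theta+o(1))$. This is (24), and Theorem 4 is proved. ∎

## References

1. Z. Brzeźniak, S. Gokhale, U. Manna, *Stochastic control of the Landau–Lifshitz–Gilbert equation*, arXiv:2309.10260.
2. Z. Brzeźniak, B. Goldys, T. Jegaraj, *Large deviations and transitions between equilibria for stochastic Landau–Lifshitz–Gilbert equation*, Arch. Ration. Mech. Anal. 226 (2017).
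3. E. Gussetti, A. Hocquet, *A pathwise stochastic Landau–Lifshitz–Gilbert equation with application to large deviations*, J. Funct. Anal. 285 (2023).
4. Z. Brzeźniak, F. Gu, L. Li, *Uniform large deviations, barrier identity and the Néel–Arrhenius law for the one-dimensional stochastic Landau–Lifshitz–Gilbert equation*, arXiv:2610.34823.
5. Y. Bruned, F. Gabriel, M. Hairer, L. Zambotti, *Geometric stochastic heat equations*, J. Amer. Math. Soc. 35 (2022).
6. M. Röckner, B. Wu, R. Zhu, X. Zhu, *Stochastic heat equations with values in a manifold via Dirichlet forms*, arXiv:1711.09570.
7. Y. Gao, K. Kirkpatrick, J. Marzuola, J. Mattingly, K. Newhall, *Limiting behaviors of high dimensional stochastic spin ensembles*, arXiv:1806.05282.
8. W. F. Brown, *Thermal fluctuations of a single-domain particle*, Phys. Rev. 130 (1963); *Thermal fluctuation of fine ferromagnetic particles*, IEEE Trans. Magn. 15 (1979).
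9. H.-B. Braun, *Statistical mechanics of nonuniform magnetization reversal*, Phys. Rev. B 50 (1994).
10. N. Berglund, B. Gentz, *Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond*, arXiv:1202.0990.
11. F. Barret, *Sharp asymptotics of metastable transition times for one dimensional SPDEs*, arXiv:1201.4440.
12. M. Brooks, G. Di Gesù, *Eyring–Kramers asymptotics for infinite-dimensional stochastic gradient systems*, arXiv:2606.16083.
13. J. Lee, I. Seo, *Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring–Kramers formula*, Probab. Theory Related Fields 182 (2022).
14. C. Landim, D. Marcondes, I. Seo, *A resolvent approach to metastability*, arXiv:2102.00998.
15. P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).
16. M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).
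17. L. Gräfner, N. Perkowski, S. Popat, *Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions*, preprint (2024).
18. K. Kuwae, T. Shioya, *Convergence of spectral structures*, Comm. Anal. Geom. 11 (2003).
19. R. Holley, S. Kusuoka, D. Stroock, *Asymptotics of the spectral gap with applications to the theory of simulated annealing*, J. Funct. Anal. 83 (1989).
20. P. Friz, N. Victoir, *A variation embedding theorem and applications*, J. Funct. Anal. 239 (2006).
21. G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge University Press (1992).
22. N. Kazamaki, *Continuous Exponential Martingales and BMO*, Lecture Notes in Math. 1579 (1994).
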